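\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,a4wide,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\comp}{\mathfrak{C}}
\newcommand{\cnt}{\mathbf{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\wi}{\mathrm{w}}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
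\newcommand{\End}{\operatorname{End}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Filt}{\operatorname{Filt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[An irreducibility criterion for parabolic induction]
{An irreducibility criterion for parabolic induction of representations of $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every irreducible representation of a general linear group over a non-archimedean local field
corresponds to an irreducible component of a commuting variety.
We determine, in terms of these components, when the representation parabolically induced from two irreducible
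representations is irreducible. Neither factor is assumed to be $\square$-irreducible.
The criterion has two parts. The first is a stable form of a condition of Lapid and M\'inguez, and it forces
the induced representation to be semisimple. The second is governed by a complex reductive group,
whose tensor product multiplicities give the full decomposition.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Fix a non-archimedean local field $F$. Zelevinsky \cite{Zel} parameterized the irreducible smooth complex representations
of all the groups $\GL_n(F)$ by multisegments, $\m\mapsto Z(\m)$. He also decided when the parabolically induced
representation $Z(\m)\times Z(\m')$ is irreducible if $\m$ and $\m'$ are single segments.
Here we decide it for arbitrary $\m$ and $\m'$.

A multisegment $\m$ also determines an irreducible component $\comp_\m$ of a variety of modules over the
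preprojective algebra $\Pi$ of type $A$. Write $\m\perp\m'$ if $\Ext^1_\Pi(x,x')=0$ for some $(x,x')\in\comp_\m\times\comp_{\m'}$.
This is the condition $\operatorname{IG}(\m,\m')$ of Lapid and M\'inguez \cite{LM20}. They conjectured that it is equivalent to the
irreducibility of $Z(\m)\times Z(\m')$ when one of the factors $\pi$ is $\square$-irreducible, meaning that $\pi\times\pi$ is irreducible.
They proved this for ladder and unitarizable $\pi$, and later for larger classes \cite{LM25,LM26}.
Recently Droschl \cite{Dro} proved it whenever one of the components is \emph{rigid}, that is, has an open orbit.
He also showed that the corresponding factor is then $\square$-irreducible, and identified the socle of the product.

All of these results require a $\square$-irreducible factor. Without one, the condition $\m\perp\m'$ does not imply irreducibility,
as Leclerc's example \cite{Lec} shows, and no criterion was proposed in \cite{LM20}.
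A sufficient condition was conjectured by Geiss and Schr\"oer in the language of dual canonical bases
(\cite[Conjecture 5.3]{GS}, see also \cite[\S3]{LM25}). It is the corollary below.

\subsection{}
Say that $\m$ and $\m'$ are \emph{entangled} if there are no nonempty open sets $U\subset\comp_\m$, $U'\subset\comp_{\m'}$ such that
$\Ext^1_\Pi$ vanishes on all of $U\times U'$.
Decomposing a general point of $\comp_\m$ into indecomposable modules expresses $\m$ as a sum of multisegments $\p$.
Let $\m^{\ps}$ be the sum of those for which $\p\perp\p$.

\begin{theorem}
For any multisegments $\m,\m'$, the representation $Z(\m)\times Z(\m')$ is irreducible if and only if
\begin{enumerate}
\item $k\m\perp k\m'$ for some integer $k\ge1$, and
\item $\m^{\ps}$ and $\m'^{\ps}$ are not entangled.
\end{enumerate}
The first condition alone implies that $Z(\m)\times Z(\m')$ is semisimple.
\end{theorem}

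\begin{corollary}
If $\m$ and $\m'$ are not entangled, then $Z(\m)\times Z(\m')$ is irreducible.
\end{corollary}

It suffices to test one explicit value of $k$ (\S\ref{poles}), and $k=1$ suffices if $\m\perp\m$.
For $\m=\m'$ the theorem specializes to the equivalence of $\square$-irreducibility and rigidity conjectured in \cite{LM18},
and for a $\square$-irreducible factor it specializes to the criterion conjectured in \cite{LM20}.

\subsection{}
When the first condition holds we can describe the whole product. To a maximal family of multisegments any two of which
(distinct or not) satisfy $\n\perp\n'$, we attach a connected complex reductive group $G$ and irreducible representations $W(\n)$ of $G$.
The product $Z(\n)\times Z(\n')$ decomposes in the same way as $W(\n)\otimes W(\n')$.
The vertices of the Dynkin diagram of $G$ are the non-rigid indecomposable members of the family, and two vertices lie in
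the same connected component exactly when they are entangled (Theorem \ref{group}).
Leclerc's example corresponds to the standard representation of $\operatorname{SL}_2$.

We do not know whether $k=1$ always suffices. This is closely related to Fei's saturation conjecture \cite[Conjecture 7.4]{Fei2}.
We also leave open the converse of the corollary, the list of root systems that occur, and the description of the socle
when the first condition fails.

\subsection{}
We work with modules over the Yangian. The first step is to show that condition (1) characterizes the absence of poles of
the normalized $R$-matrices. (That $\m\perp\m'$ excludes poles is due to Droschl, see \cite[Theorem 2.2]{Dro}.)
Next, a non-scalar endomorphism of the product splits off a tensor factor from each side, and these factors satisfy $\n\perp\n$.
Finally, for such modules, the weight spaces on a suitable face of the weight polytope form a fibre functor,
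and $G$ is obtained by Tannakian reconstruction.

The geometric notions are set up in \S\ref{sec: notation}. In \S\ref{sec: results} we state three intermediate results and deduce
the main theorem from them. They are proved in \S\ref{sec: proofs}, using tools developed in \S\ref{sec: prep}.

\section{Notation and preliminaries}\label{sec: notation}

\subsection{}
Everything we consider factors over cuspidal lines, so we fix one line and identify it with $\Z$.
A segment is an interval $[a,b]$, and $\ell=b-a+1$ always denotes its length. A multisegment is a finite formal sum of segments.
Taking contragredients corresponds to the involution $\m\mapsto\m^\vee$ given by $[a,b]\mapsto[-b,-a]$.

Let $V$ be a finite-dimensional $\Z$-graded vector space over $\C$. A subscript $d$ on a space of maps indicates degree $d$.
A $\Pi$-module structure on $V$ is a commuting pair $x=(A,B)\in\End(V)_1\times\End(V)_{-1}$.
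Its \emph{type} is the multisegment given by the graded Jordan blocks of $A$.
The modules of type $\m$ form the conormal bundle $\comp^\circ_\m$ of an orbit $\mathcal O_\m\subset\End(V)_1$.
It is smooth and irreducible of dimension $\dim\End(V)_1$. Its closure is $\comp_\m$, and its fibre over the Jordan form is a vector space $\cnt_\m$.

\subsection{}
We say that $\m$ and $\m'$ are \emph{orthogonal} if $\m\perp\m'$, and \emph{stably orthogonal} if $k\m\perp k\m'$ for some $k\ge1$.
Both relations are symmetric. If $\m\perp\m'$, then the modules isomorphic to some $x\oplus x'$ with $(x,x')\in\comp_\m\times\comp_{\m'}$
are dense in $\comp_{\m+\m'}$, and we call $\m$ a \emph{summand} of $\m+\m'$.
We call $\m$ \emph{indecomposable} if a general point of $\comp_\m$ is indecomposable.
Every multisegment is uniquely a sum $\sum\p_i$ of indecomposable ones with $\p_i\perp\p_j$ for $i\ne j$. (See \cite{CBS,AL}.)
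The general dimension of $\Ext^1_\Pi$ is additive over orthogonal sums. Hence (stable) orthogonality passes to summands.

We call $\m$ \emph{pseudorigid} if $\m\perp\m$ (cf.\ \cite{LS}). Write $\m=\m^{\ps}+\m^{\wi}$, where $\m^{\ps}$ is the sum of the pseudorigid $\p_i$.

\subsection{}
A module of type $\m$ is \emph{generic} if it lies in every nonempty conjugation-invariant open subset of $\comp_\m$ that is defined over $\Qb$.
A generic module of type $\sum\p_i$ is a direct sum of generic modules of the types $\p_i$.

Two multisegments are entangled if and only if some irreducible component of the closed set
$\{\Ext^1_\Pi\ne0\}\subset\comp_\m\times\comp_{\m'}$ dominates both factors. These components are invariant and defined over $\Qb$.
So $\m$ and $\m'$ are entangled if and only if $\Ext^1_\Pi(x,x')\ne0$ for some generic $x$ of type $\m$ and some generic $x'$ of type $\m'$.
(The two modules need not be independent of each other.) It follows that $\m$ and $\m'$ are entangled if and only if
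they have entangled indecomposable summands, and that $\m$ is entangled with itself if and only if it is not rigid.

\section{Statement of the results}\label{sec: results}

\subsection{}\label{stable}
We begin with the properties of stable orthogonality.

\begin{proposition}
\begin{enumerate}
\item If $Z(\m)\times Z(\m')$ is irreducible, then $\m$ and $\m'$ are stably orthogonal.
\item If $\m_0$ is stably orthogonal to $\m$ and $\m'$, and $Z(\n)$ is a subquotient of $Z(\m)\times Z(\m')$, then $\m_0$ is stably orthogonal to $\n$.
\item If $\m$ is stably orthogonal to itself and to $\m'$, then $\m\perp\m'$. In particular, $\m$ is pseudorigid.
\end{enumerate}
\end{proposition}

\subsection{}\label{reduce}
Any remaining reducibility comes from pseudorigid summands.

\begin{proposition}
Suppose that $\m$ and $\m'$ are stably orthogonal and that $Z(\m)\times Z(\m')$ is reducible.
Then there are pseudorigid summands $\ft$ of $\m$ and $\ft'$ of $\m'$ such that $Z(\ft)\times Z(\ft')$ is reducible.
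\end{proposition}

\subsection{}\label{group}
Fix a finite interval $\Omega\subset\Z$. Let $\NN$ be a set of multisegments supported in $\Omega$ which is maximal subject to
$\n\perp\n'$ for all $\n,\n'\in\NN$ (including $\n=\n'$). It is closed under sums and summands.
By uniqueness of decomposition, it is the free commutative monoid on its indecomposable members $\p_1,\dots,\p_r$.
(They are linearly independent, hence finite in number.)

\begin{theorem}
There are a connected reductive group $G$ over $\C$, an additive map $\lambda$ from $\NN$ to the dominant weights of $G$, and an injective
homomorphism $\alpha\mapsto\underline\alpha$ from the root lattice to the group generated by $\NN$, with the following properties.
Let $W(\n)$ be the irreducible representation of highest weight $\lambda(\n)$.
\begin{enumerate}
\item For $\n,\n'\in\NN$ we have
\[
Z(\n)\times Z(\n')\simeq\bigoplus_\alpha Z(\n+\n'+\underline\alpha)^{\oplus c_\alpha},
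\]
where $c_\alpha$ is the multiplicity in $W(\n)\otimes W(\n')$ of the irreducible representation of highest weight $\lambda(\n)+\lambda(\n')-\alpha$.
All the multisegments that occur belong to $\NN$.
\item $\n$ and $\n'$ are entangled if and only if some simple factor of $G$ acts non-trivially on both $W(\n)$ and $W(\n')$.
\item The relation $\langle\lambda(\p_a),\alpha^\vee\rangle\ne0$ is a bijection between the non-rigid $\p_a$ and the simple roots $\alpha$.
\end{enumerate}
\end{theorem}

Recall that $W(\n)\otimes W(\n')$ is reducible exactly when some simple factor acts non-trivially on both tensor factors.
Thus, for $\n,\n'\in\NN$, reducibility of $Z(\n)\times Z(\n')$ is equivalent to entanglement.

\subsection{}\label{main}
These three results give the theorem of the introduction in a more precise form.

\begin{theorem}
If $\m$ and $\m'$ are not stably orthogonal, then $Z(\m)\times Z(\m')$ is reducible.
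Otherwise, $\m^{\ps}$ and $\m'^{\ps}$ belong to some $\NN$ as above, and
\[
Z(\m)\times Z(\m')\simeq\bigoplus_\alpha Z(\m+\m'+\underline\alpha)^{\oplus c_\alpha},
\]
where the $c_\alpha$ are the multiplicities for $W(\m^{\ps})\otimes W(\m'^{\ps})$.
In this case the product is irreducible if and only if $\m^{\ps}$ and $\m'^{\ps}$ are not entangled.
\end{theorem}

\begin{proof}
The first assertion and the existence of $\NN$ follow from parts (1) and (3) of Proposition \ref{stable}.
Since $\m^{\wi}$ has no nonzero pseudorigid summand, Proposition \ref{reduce} shows that
$Z(\m^{\wi})\times Z(\n)\simeq Z(\m^{\wi}+\n)$ for every $\n$ stably orthogonal to $\m^{\wi}$. The same holds for $\m'^{\wi}$. Hence
\[
Z(\m)\times Z(\m')\simeq Z(\m^{\wi})\times\bigl(Z(\m^{\ps})\times Z(\m'^{\ps})\bigr)\times Z(\m'^{\wi}).
\]
Decompose the middle factor by Theorem \ref{group}. If $Z(\n)$ is one of its constituents, then $\n$ is stably orthogonal
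to $\m^{\wi}$ and $\m'^{\wi}$ by Proposition \ref{stable}(2). Applying the previous observation twice gives
$Z(\m^{\wi})\times Z(\n)\times Z(\m'^{\wi})\simeq Z(\m^{\wi}+\n+\m'^{\wi})$.
\end{proof}

\begin{example}
Leclerc's multisegment $\m=[1,2]+[-1,1]+[0,0]+[-2,-1]$ is pseudorigid, and $Z(\m)\times Z(\m)$ is the sum of $Z(2\m)$ and
an irreducible product of two ladder representations \cite{LM20}. The second summand is $\square$-irreducible, so $\bigwedge^2W(\m)$ is a line.
Thus $\dim W(\m)=2$, and the $k$-fold product of $Z(\m)$ is semisimple of length $\binom{k}{\lfloor k/2\rfloor}$.
\end{example}

\section{Some preparation}\label{sec: prep}

From now on all segments lie in a finite interval $\Omega$, and $n$ is an integer larger than $2\#\Omega+2$.

\subsection{Flags and strip modules}\label{strip}
A \emph{flag} in $V$ is a chain of graded subspaces $V=\F^0\supset\dots\supset\F^n=0$. Its \emph{weight} is $v=(\dim\F^i_k)_{i\ge0,k\in\Z}$,
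and we put $|v|=\sum v_{i,k}$. It is an \emph{$A$-flag} if $A\F^i\subset\F^{i+1}$ for all $i$, and an \emph{$x$-flag}, for $x=(A,B)$,
if in addition $B\F^i\subset\F^i$. If $x$ has type $\m$, we write $v_\m$ for the weight of the smallest $x$-flag $(A^iV)$.
The map $\m\mapsto v_\m$ is additive and injective.

Give the polynomial ring $\sS=\C[\iota,A,B]$ the bigrading in which $\iota,A,B$ have degrees $(-1,0)$, $(1,1)$, $(0,-1)$, and let $\sS_0=\C[\iota,A]$.
A \emph{strip module} is a finite-dimensional bigraded module $y$ with $y_{i,k}=0$ unless $0<i<n$.
Once $k$ is confined to a large finite interval, these are the modules over a finite-dimensional algebra
(of the kind used in \cite{HL}). We regard the dimension vector $\dv y$ as a weight with $v_{0,k}=0$.
Unadorned $\Hom$ and $\Ext$ refer to bigraded $\sS$-modules and bidegree zero. Define strip modules
\[
K(x)_{i,k}=(\ker A^{n-i}/\Im A^i)_k,\qquad H(x)_{i,k}=(\ker A^i/\Im A^{n-i})_{k-i}.
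\]
The variables $\iota,A,B$ act on $K(x)$ through the operators $1,A,B$, and on $H(x)$ through $A,1,B$.
The $x$-flags correspond to the submodules $y\subset K(x)$, the weight being $v_\m+\dv y$.

For a single segment $[a,b]$, inspection of the monomial bases shows that, among strip $\sS_0$-modules,
$H(x)$ is the projective with top in bidegree $(\ell,b+1)$ and $K(x)$ is the injective with socle in bidegree $(\ell,b)$.
Consequently $\End_{\sS_0}(H(x))_d$ is the centralizer of $A$ in $\End(V)_d$, where $d$ stands for bidegree $(0,d)$.
For $x'$ on $V'$, the connecting maps $\xi\mapsto\sum_jA^j\xi A^{i-1-j}$ give an isomorphism
\begin{equation}\label{connect}
\Hom(V,V')_{d+1}/[A,\Hom(V,V')_d]\simeq\Hom_{\sS_0}(H(x),K(x'))_d,
\end{equation}
since for a segment both sides are $(V'/A^\ell V')_{b+1+d}$.

For a strip module $y$, consider
\[
\T_x(y):\Hom_{\sS_0}(H(x),y)_0\to\Hom_{\sS_0}(H(x),y)_{-1},\qquad f\mapsto Bf-fB.
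\]
Its source is $\bigoplus y_{\ell,b+1}$ and its target is $\bigoplus y_{\ell,b}$, summed over the segments of $\m$.
Its kernel is $\Hom(H(x),y)$. Composition, followed by \eqref{connect} and the trace, pairs $\Hom_{\sS_0}(H(x),y)_d$ perfectly with
$\Hom_{\sS_0}(y,K(x))_{-1-d}$. So the cokernel is dual to $\Hom(y,K(x))$, and
\begin{equation}\label{euler}
\dim\Hom(y,K(x))-\dim\Hom(H(x),y)=\theta_\m(y):=\sum_{[a,b]\in\m}(\dim y_{\ell,b}-\dim y_{\ell,b+1}).
\end{equation}

The group $\Ext^1_\Pi(x,x')$ is the middle cohomology of the Koszul complex of $[A,\cdot]$ and $[B,\cdot]$ on $\Hom(V,V')$.
By \eqref{connect} we get an exact sequence (cf.\ \cite[\S9]{AL})
\begin{equation}\label{ext}
0\to\Hom(H(x'),K(x))^*\to\Ext^1_\Pi(x,x')\to\Hom(H(x),K(x'))\to0.
\end{equation}
Let $e(\m,\m')$ be the minimum of $\dim\Hom(H(x),K(x'))$ on $\comp^\circ_\m\times\comp^\circ_{\m'}$.
Then $\m\perp\m'$ if and only if $e(\m,\m')=e(\m',\m)=0$. The function $e$ is subadditive in each variable, and $e(\m,\m')=e(\m'^\vee,\m^\vee)$.

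Given a linear form $\theta$, a strip module $s$ is \emph{semistable} if $\theta(s)=0$ and $\theta\ge0$ on its submodules.
Semistable modules form an abelian category, whose simple objects are called \emph{stable}.

\subsection{}\label{fei}
We use the following theorem of Fei \cite[Theorem 3.6]{Fei}. Let $P_1,P_0$ be projective modules over a finite-dimensional algebra, and let $y$ be a module
all of whose submodules $y'$ satisfy $\dim\Hom(P_0,y')\le\dim\Hom(P_1,y')$. Then, for some $k\ge1$, a general map $P_1^k\to P_0^k$
induces an injection $\Hom(P_0^k,y)\to\Hom(P_1^k,y)$.

\begin{lemma}
If $\theta_\m\ge0$ on the submodules of $y$, then $\Hom(H(x),y)=0$ for some $k\ge1$ and some $x$ of type $k\m$.
\end{lemma}

\begin{proof}
By Yoneda's lemma, the maps between the projectives representing the source and target of $\T_x$ correspond to the transformations
$f\mapsto\sum_{j\ge0}B^jf\mu_j$, where $\mu_j\in\End(V)_{j-1}$ commutes with $A$.
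It suffices to show that a general one is some $\T_{(A,B')}$, $B'\in\cnt_{k\m}$, composed with an automorphism
$f\mapsto\sum_{j\ge0}B^jf\nu_j$, where $\nu_j$ has degree $j$. This holds because $(\nu,B')\mapsto\mu$ has surjective differential at $\nu=1$, $B'=0$.
\end{proof}

\subsection{Extremal flags}\label{mukai}
Let $\theta$ be a rational linear form on weights. The $x$-flags that minimize $\theta$ are closed under sums and intersections (cf.\ \cite{BKT}).
Let $\F_-\subset\F_+$ be the smallest and the largest. On a dense open subset of $\comp^\circ_\m$ they depend algebraically on $x$,
and have constant weights $v^\pm_\theta(\m)$.

\begin{lemma}
The map $\m\mapsto v^+_\theta(\m)$ is injective.
\end{lemma}

The proof adapts Mukai's Chern class argument for the connectedness of moduli spaces \cite{Muk}.

\begin{proof}
It is enough to prove, for every $\theta$, that $v^+_\theta(\m)=v^+_\theta(\m')$ implies $v^-_\theta(\m)=v^-_\theta(\m')$.
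Indeed, replace $\theta$ by $\theta+t|\cdot|$ and let $t$ increase from $0$. The minimizing flag changes at finitely many values of $t$,
passing each time from $\F_+$ to $\F_-$, and its final weight is $v_\m$.

Take general $x,x'$ of types $\m,\m'$, with flags $\F_\pm,\F'_\pm$ and corresponding submodules $y_\pm,y'_\pm$. Let $s=y_+/y_-$.
By symmetry it suffices to show that $y'_+$ has a quotient of dimension vector $\dv s$.
Note that $\theta\le0$ on quotients of $y_\pm$, while $\theta>0$ on nonzero submodules of $K(x)/y_+$.
We regard an $x$-flag as the $\sS$-module $\F=\bigoplus_{i\in\Z}\F^i$, where $\F^i=V$ for $i<0$, $\F^i=0$ for $i>n$, and $\iota$ acts by inclusion.
It is a submodule of $\mathcal V=V[\iota^{\pm1}]$ and is free over $\C[\iota]$.
The corresponding $y\subset K(x)$ is the largest strip quotient of $\F$, and $K(x)/y$ is the largest strip submodule of $\mathcal V/\F$.

\emph{Deformations of $s$.}
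For $x$-flags $\F,\F'$ let $\Fil^a_d(\F,\F')\subset\End(V)_d$ consist of the maps taking each $\F^i$ into $\F'^{i+a}$.
Then $\Ext^*(\F,\F')$ is the cohomology of the Koszul complex
\[
\Fil^0_0\to\Fil^1_1\oplus\Fil^0_{-1}\to\Fil^1_0.
\]
Under the trace form, the annihilator of $\Fil^a_d(\F,\F')$ is $\Fil^{1-a}_{-d}(\F',\F)$. Hence a nonzero functional on $\Ext^2(\F,\F')$
is given by an element of $\End(V)_0$ that induces a nonzero homomorphism $\F'\to\mathcal V/\F$.
Since $\Hom(y_\pm,K(x)/y_+)=0$, we get $\Ext^2(\F_+,\F_\pm)=0$.

The vanishing of $\Ext^2(\F_+,\F_+)$ shows that the scheme of pairs consisting of a module and a flag for it is smooth at $(x,\F_+)$.
Its dimension there is $\dim\Fil^1_1+\dim\Fil^0_{-1}=\dim\End(V)_1$, because the variety of all flags of the given weight has dimension $\dim\Fil^1_0$.
So the section $x\mapsto(x,\F_+)$ over $\comp^\circ_\m$ is a local isomorphism, and the Kodaira--Spencer map
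$T_x\comp^\circ_\m\to\Ext^1(\F_+,\F_+)$ is onto. As $\Ext^2(\F_+,\F_-)=0$, its composition with $\Ext^1(\F_+,\F_+)\to\Ext^1(\F_+,s)$ is also onto.
The surjection $\F_+\to s$ varies with $x$, so this composition factors through $\Ext^1(s,s)$.
Therefore the variety $\operatorname{Rep}$ of strip module structures on the space underlying $s$, with its group $\GL_s$ of base changes, satisfies
\begin{equation}\label{moduli}
\dim_s\operatorname{Rep}-\dim\GL_s\ge\dim\Ext^1(\F_+,s)-\dim\End(s)\ge\dim\Ext^1(\F_+,s)-\dim\Hom(\F_+,s).
\end{equation}

\emph{A Chern number.}
Let $\mathcal Q$ be the moduli space of pairs $(s',f)$, where $s'$ is semistable of dimension vector $\dv s$, and $f:\F_+\to s'$ is a bigraded
\emph{linear} map whose image lies in no proper semistable submodule. This is a moduli space of stable framed modules over
a finite-dimensional algebra, so it is projective and has a universal family \cite{Kin}. It depends on $\F_+$ only through its weight.

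The Koszul complex of $\iota,A,B$ is a complex $C^0\to C^1\to C^2\to C^3$ of vector bundles on $\mathcal Q$ that computes $\Ext^*(\F_+,s')$ in each fibre.
The three bidegrees add up to zero, so $\Ext^j(\F_+,s')$ is dual to $\Ext^{3-j}(s',\F_+)$.
Now $\Ext^*(s',\mathcal V)=0$, whence $\Hom(s',\F_+)=0$ and $\Ext^1(s',\F_+)=\Hom(s',K(x)/y_+)=0$.
Thus $\mathcal Z=\ker(C^1\to C^2)$ is a vector bundle. Its class $[C^1]-[C^2]+[C^3]$ depends only on the weight of $\F_+$.

The coboundary of $f$ is a section of $\mathcal Z$. It vanishes exactly when $f$ is a homomorphism.
In that case the image of $f$ is a quotient of $y_+$ and a submodule of $s'$, so it is semistable and equals $s'$.
The zeros are therefore the quotients of $y_+$ of dimension vector $\dv s$, and $s$ is the only one.
By \eqref{moduli}, some irreducible component $\mathcal Q_0$ through this zero has dimension at least $\rk\mathcal Z$.
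As the zero is isolated, equality holds and $\int_{\mathcal Q_0}c_{\mathrm{top}}(\mathcal Z)>0$.
The bundle constructed from $\F'_+$ has the same Chern classes. So its section has a zero as well, which is the required quotient of $y'_+$.
\end{proof}

\subsection{The Yangian}\label{yangian}
We recall some standard facts, referring to \cite{Mol,CP} for generalities.
Let $Y=Y(\mathfrak{gl}_n)$, with coproduct $\Delta t_{ij}(u)=\sum_kt_{ik}(u)\otimes t_{kj}(u)$. Let $\C^n(k)$ be the module with $t_{ij}(u)=\delta_{ij}+E_{ij}/(u-k)$.
We write $X(z)$ for the shift of a module $X$ by $z$.

\subsubsection{}\label{functor}
Passing to affine and then to degenerate affine Hecke algebras \cite{BK,Lus89}, and applying the Drinfeld functor \cite{Dri,Ara}, gives an exact monoidal functor
from finite length representations on our cuspidal line to $Y$-modules. It takes the $Z(\m)$ to distinct simple modules $L_\m$,
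with $L_{[k,k]}=\C^n(k)$ and with $L_{[a,b]}$ fundamental. On representations whose cuspidal support has fewer than $n$ elements it is an equivalence
onto a full subcategory closed under subquotients. So the semisimplicity of a given product can be checked over $Y$, with $n$ large.
(Other conventions reverse products or replace $\m$ by $\m^\vee$, which does not affect our statements.)

\subsubsection{}\label{weights}
Let $Q_i(u)$ be the principal $i\times i$ quantum minor. The coefficients of the $Q_i$ generate a commutative algebra $\Gamma$.
Each of our modules is a sum of \emph{weight spaces} $X_v$, on which $Q_i(u)$ has the single eigenvalue
$\prod_k\bigl(\frac{u-k+1}{u-k}\bigr)^{v_{0,k}-v_{i,k}}$. Characters are multiplicative, and $L_\m$ has a highest vector $\xi_\m$ of weight $v_\m$.

The weight spaces of $L_\m$ are described as follows (\cite{Var}, \cite[\S\S13--14]{Nak}, \cite[Ch.\ 8]{CG}).
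Let $\tilde M_v$ be the smooth variety of pairs $(A',\F)$, where $\F$ is an $A'$-flag of weight $v$.
Let $A\in\mathcal O_\m$ be in Jordan form, and let $N$ be a complement to $T_A\mathcal O_\m$ stable under the torus that rescales the Jordan blocks.
Let $M\subset\tilde M_v$ be the inverse image of $A+N$, which is smooth, and let $\Phi\subset M$ be the projective variety of $A$-flags of weight $v$.
Intersection in $M$ is a bilinear form $\langle\cdot,\cdot\rangle$ on $H_*(\Phi)$, and $(L_\m)_v$ is the quotient of $H_*(\Phi)$ by its radical.
Equivalently, it is the multiplicity space of the skyscraper sheaf at $A$ in the direct image of the constant sheaf of $M$.
On this space,
\begin{equation}\label{chern}
Q_i(u)=\frac{P_i(u+1)}{P_i(u)},\qquad P_i(u)=\prod_kc(V_k/\F^i_k;u-k),\qquad c(\E;z)=\sum_jc_j(\E)z^{\rk\E-j}.
\end{equation}

\subsubsection{}\label{rmatrix}
There are intertwiners $X(z)\otimes X'\to X'\otimes X(z)$, rational in $z$, which are natural and multiplicative on subquotients of sums of
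tensor products of given modules $\C^n(k)$. For $\C^n(k)$ and $\C^n(l)$ the intertwiner is the flip plus $(z+k-l)^{-1}$.
For $L_\m$ and $L_{\m'}$, let $R_{\m,\m'}(z)$ be the multiple that takes $\xi_\m\otimes\xi_{\m'}$ to $\xi_{\m'}\otimes\xi_\m$.
Its inverse is $R_{\m',\m}(-z)$.

We have $\Delta Q_i=Q_i\otimes Q_i$ up to terms that decrease $|v|$ in the first factor and increase it in the second.
So there is a unique operator $\J(z)$ on $X(z)\otimes X'$, unitriangular in this sense, which intertwines the $Q_i\otimes Q_i$ with the $\Delta Q_i$.
It is rational in $z$ and natural. Conjugation by the operators $\J$ turns the intertwiner above into the flip composed with an operator $R^0(z)$,
which we now describe (cf.\ \cite{GTW}).
Call $(i,k)$ a \emph{box} of $v$, with multiplicity $v_{i-1,k}-v_{i,k}$. On $X_v\otimes X'_{v'}$ the operator $R^0(z)$ has the single eigenvalue
\begin{equation}\label{r}
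r(v,v';z)=\prod_{\substack{(i,k)\text{ box of }v\\(j,l)\text{ box of }v'}}r_{ij}(z+k-l),\qquad
r_{ij}(w)=\begin{cases}1&i<j,\\(w+1)/w&i=j,\\(w^2-1)/w^2&i>j.\end{cases}
\end{equation}
The operator itself is given by the same product, with $k$ and $l$ running over the roots of $P_i/P_{i-1}$ and $P_j/P_{j-1}$ on the two factors.
This is a ratio of resultants, so it lies in the image of $\Gamma\otimes\Gamma$.
(For two vector representations these formulas are a $2\times2$ computation. They follow by multiplicativity for tensor products of vector
representations with general parameters, where $\Gamma$ has simple spectrum, and then in all cases by continuity.)
For $v=v_\m$ the product telescopes:
\begin{equation}\label{top}
R^0(z)\text{ acts on }\xi_\m\otimes X'\text{ as }\prod_{[a,b]\in\m}Q_\ell(z+b).
\end{equation}

\subsection{}\label{support}
The next lemma is an elementary case of localization by a cosection \cite{KL}.

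\begin{lemma}
Let $x=(A,B)$ be any module of type $\m$. A class $c\in H^*(\Phi)$ that vanishes on the variety $\Phi^x$ of $x$-flags of weight $v$
acts as zero on $(L_\m)_v$. In particular, every weight of $L_\m$ is the weight of an $x$-flag.
\end{lemma}

\begin{proof}
The function $f(A',\F)=\tr B(A'-A)$ vanishes on $\Phi$. At a point of $\Phi$, its differential kills the directions given by conjugation, since $[A,B]=0$.
So the point is critical for $f|_M$ if and only if it is critical on $\tilde M_v$. This means that $B$ annihilates $\Fil^1_1(\F,\F)$, that is, $\F\in\Phi^x$.
For $b\in H_*(\Phi)$, the class $c\cap b$ is represented by a compact cycle in $\Phi\setminus\Phi^x$.
The gradient flow of $\operatorname{Re}f$ moves this cycle off $\Phi$. Hence $c\cap b$ is in the radical.
\end{proof}

We deduce an equality of Newton polytopes of the kind conjectured in \cite{Fei}.

\begin{corollary}
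For generic $x$ of type $\m$, the weights of $L_\m$ and the weights of $x$-flags have the same convex hull.
\end{corollary}

\begin{proof}
Fix $V$, and let $\mu$ be the number of types of modules on $V$. For any such module $x$, put $\chi_x=\sum_v\chi(\Phi^x)e^v$, using Euler characteristics.
On a subquotient of $x$, the filtration by the subspaces of degree $\le k$ is a filtration by submodules exactly when $A=0$ there.
So each function $x\mapsto\chi(\Phi^x)$ is a product of divided powers of generators in Lusztig's algebra of constructible functions.
The relevant graded piece of that algebra has dimension $\mu$ \cite[\S12]{Lus91}. Hence the $\chi_x$ span a space of dimension at most $\mu$.
For $B=0$ they are the characters of the tensor products of fundamental modules. So the characters of the $L_\m$ form a basis of this space.

Let $\theta$ separate all weights of flags in $V$, and write $v(\m)=v^\pm_\theta(\m)$. For generic $x$ of type $\m$,
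the term of $\chi_x$ with least $\theta$ is $e^{v(\m)}$. By Lemma \ref{mukai} these exponents are distinct.
Hence the elements supported in $\theta>\theta(v(\m))$ form a subspace of dimension $\#\{\m':\theta(v(\m'))>\theta(v(\m))\}$.
By the lemma above it contains the characters of the corresponding $L_{\m'}$, so it does not contain that of $L_\m$.
Using the lemma again, $v(\m)$ is the weight of $L_\m$ with least $\theta$.
\end{proof}

\subsection{}\label{smith}
Call $\E$ \emph{tautological} if it is an integer combination of the bundles $\F^i_k$ and the trivial line bundle on $\Phi$.
For a prime $p$, let $M^{(p)}$ and $\Phi^{(p)}$ be the varieties attached to $p\m$ and $pv$, formed using $V\otimes\C^p$, $A\otimes1$ and $N\otimes\End(\C^p)$.
Define $\E^{(p)}$ on $\Phi^{(p)}$ by replacing $\F^i_k$ with $\Hom(\C^p,\F^i_k)$ and the trivial line bundle with $\End(\C^p)$. Its rank is $p^2\rk\E$.

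\begin{lemma}
Suppose that $c_i(\E)$ acts non-trivially on $(L_\m)_v$ for some $i>\rk\E$. Then there is $j>\rk\E$ such that
$c_{p^2j}(\E^{(p)})$ acts non-trivially on $(L_{p\m})_{pv}$ for all large primes $p$.
\end{lemma}

\begin{proof}
The relation ``precedes'' on segments has no cycles. So the torus rescaling the Jordan blocks has a general cocharacter with negative weights on $N$.
It has finitely many fixed points on $M$, and their attracting cells pave $\Phi$. Order the cells by the weights of an ample line bundle at the fixed points,
so that the boundary of a cell lies in smaller cells. The closures of the cells form a basis of $H_*(\Phi,\Z)$.
Put $\rho=\rk\E$. Choose a minimal pair of cells $(a,b)$ such that $I=\langle\bar a,c_j(\E)\bar b\rangle\ne0$ for some $j>\rho$.
Necessarily $j=\dim a+\dim b-\dim M$. Let $p>\dim M+2$ be prime to $I$.

Let $\Xi\simeq(\Z/p)^2\subset\operatorname{PGL}_p$ be the image of the Heisenberg group. It acts on $M^{(p)}$ and on $\E^{(p)}$, and its fixed locus is $M$.
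Along $M$, the tangent bundle of $M^{(p)}$ and $\E^{(p)}$ are the tensor products of $TM$ and $\E$ with $\End(\C^p)$, which is the regular representation of $\Xi$.
So the centre of $a$ remains an isolated fixed point of the cocharacter in $M^{(p)}$. Its attracting cell $a^{(p)}\subset\Phi^{(p)}$ has dimension $p^2\dim a$
and meets $M$ in $a$, and its boundary meets $M$ only in smaller cells.

We use $\Xi$-equivariant cohomology with coefficients in $\mathbb F_p$, modulo the nilpotent elements of $H^*(B\Xi)$.
The polynomial $\phi(z)=\prod_{\chi\in\hat\Xi}(z+\chi)$ is additive and monic of degree $p^2$, and $\phi(z)\equiv Dz$ modulo $z^p$, where $D=\prod_{\chi\ne0}\chi$.
Since $p$ is large, the normal bundle of $M$ has Euler class $D^{\dim M}$, and
\[
c(\E^{(p)};z)|_M=\sum_iD^ic_i(\E)\phi(z)^{\rho-i}.
\]
By the localization theorem, after inverting $D$ the class of $\overline{a^{(p)}}$ is $D^{-\dim a}[\bar a]$ plus a combination of smaller cells,
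and similarly for $b$. Now expand $\langle\overline{a^{(p)}},c(\E^{(p)};z)\overline{b^{(p)}}\rangle$ in powers of $z^{-1}$.
The terms with $i\le\rho$ are polynomials in $z$. By minimality of $(a,b)$, the remaining terms add up to $I\phi(z)^{\rho-j}$.
Comparing coefficients of $z^{p^2(\rho-j)}$, we find that the ordinary intersection number
$\langle\overline{a^{(p)}},c_{p^2j}(\E^{(p)})\overline{b^{(p)}}\rangle$ is congruent to $I$ modulo $p$.
\end{proof}

\section{Proofs}\label{sec: proofs}

\subsection{Poles of $R$-matrices}\label{poles}

\begin{lemma}
The following conditions are equivalent.
\begin{enumerate}
\item $e(k\m,k\m')=0$ for some $k\ge1$.
\item $R_{\m,\m'}(z)$ is regular at $z=0$.
\item $\theta_\m(v-v_{\m'})\ge0$ for every weight $v$ of $L_{\m'}$.
\item $\theta_\m\ge0$ on the submodules of $K(x')$, for generic $x'$ of type $\m'$.
\item $e(k\m,\m')=0$ for some $k\ge1$.
\end{enumerate}
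In particular, $\m$ and $\m'$ are stably orthogonal if and only if $R_{\m,\m'}$ is regular and invertible at $0$.
\end{lemma}

\begin{proof}
The implications $(3)\Rightarrow(4)\Rightarrow(5)\Rightarrow(1)$ follow from Corollary \ref{support}, Lemma \ref{fei} and subadditivity.

We claim that $R_{\m,\m'}$ has the same order at $0$ as its block $\xi_\m\otimes L_{\m'}\to L_{\m'}\otimes\xi_\m$.
Let $Q_i^+$ be the quantum minor with rows $1,\dots,i$ and columns $1,\dots,i-1,i+1$. These are raising operators, and
$\Delta Q_i^+=Q_i\otimes Q_i^+$ up to terms that strictly raise the first factor and do not raise the second.
The subspace $\xi_\m\otimes L_{\m'}$ generates $L_\m\otimes L_{\m'}$ and is stable under the $Q_i^+$.
So its image under the leading coefficient of $R_{\m,\m'}$ contains a nonzero vector killed by all $Q_i^+$.
The component of this vector that is highest in the second factor is killed by all $Q_i\otimes Q_i^+$, so it lies in $L_{\m'}\otimes\xi_\m$. This proves the claim.

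By \eqref{top} and \eqref{chern}, the block acts on $(L_{\m'})_v$ as a unit times $c(\E;z)$, where
\[
\E=\sum_{[a,b]\in\m}(y_{\ell,b}-y_{\ell,b+1}),\qquad y_{i,k}=(\F^i/A^iV')_k,\qquad\rk\E=\theta_\m(v-v_{\m'}).
\]
So (2) says that $c_j(\E)$ acts trivially on $(L_{\m'})_v$ for all $v$ and all $j>\rk\E$. The case $j=0$ gives $(2)\Rightarrow(3)$.

Let $x,x'$ be such that $E=\Hom(H(x),K(x'))$ has dimension $e(\m,\m')$. On $\Phi^{x'}$, the maps $\T_x(y)$ form a morphism of bundles $\E_1\to\E_0$
with $\E=\E_0-\E_1$. Here $\E_1$ is a subbundle of the trivial bundle with fibre $\Hom_{\sS_0}(H(x),K(x'))_0$, and all the kernels lie in $E$.
After choosing a projection onto $E$, we get an embedding of $\E_1$ as a subbundle of $\E_0\oplus E$.
By Lemma \ref{support}, $c_j(\E)$ acts trivially for $j>\rk\E+e(\m,\m')$.

If (2) fails, this bound for the pair $(p\m,p\m')$ and Lemma \ref{smith} give $e(p\m,p\m')\ge p^2$ for all large primes $p$.
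On the other hand, (1) and subadditivity give $e(p\m,p\m')=O(p)$. Thus $(1)\Rightarrow(2)$.
\end{proof}

\begin{remark}
Condition (5) says that a certain space of matrices has full non-commutative rank.
Their size is at most the product $k_0$ of the numbers of segments of $\m$ and $\m'$.
By the bound of Derksen and Makam \cite{DM}, nonzero $\m,\m'$ are stably orthogonal if and only if $k_0\m\perp k_0\m'$.
We will not use this.
\end{remark}

\subsection{Proof of Proposition \ref{stable}}\label{pfstable}
If $L_\m\otimes L_{\m'}$ is simple, then the leading coefficient of $R_{\m,\m'}$ is an isomorphism.
It is then nonzero on $\xi_\m\otimes\xi_{\m'}$, so there is no pole. This gives (1).

In (2), the product of $R_{\m_0,\m}$ and $R_{\m_0,\m'}$ is regular and invertible at $0$. It induces an intertwiner with the same property on $L_{\m_0}(z)\otimes L_\n$.
This is a scalar multiple of $R_{\m_0,\n}$, and the scalar is a unit, as one sees on the highest weight line.

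For (3), duality reduces us to showing that $e(\m,\m')=0$. By the dual of Lemma \ref{poles}, $e(\m,k\m)=0$ for some $k$.
By \eqref{euler}, $\theta_\m\le0$ on the quotients of $H(x)$ for general $x$ of type $\m$.
Fix a generic $x'$ of type $\m'$. Then $\theta_\m\ge0$ on the submodules of $K(x')$, so any homomorphism $H(x)\to K(x')$ lands in the largest $\theta_\m$-semistable submodule.
It suffices to show that $\Hom(H(x),s)=0$ for a fixed stable $s$ and general $x$.

A nonzero homomorphism $H(x)\to s$ is onto, by stability. If $f\in\Hom_{\sS_0}(H(x),s)_0$ is onto, then by projectivity so is the map
$\cnt_\m\to\Hom_{\sS_0}(H(x),s)_{-1}$, $B'\mapsto fB'$. Hence the pairs $(B',f)$ with $f$ onto and $fB'=Bf$ form a variety of dimension at most
$\dim\cnt_\m-\theta_\m(s)=\dim\cnt_\m$. Since $f$ can be rescaled, this variety does not dominate $\cnt_\m$. \qed

\subsection{Proof of Proposition \ref{reduce}}
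The centre of $Y$ acts by scalars on the modules in question, so here we replace $Y$ by the Yangian of $\g=\mathfrak{sl}_n$.
In Drinfeld's first presentation it is generated by $\g$ and a copy $J(\g)$ of the adjoint representation, and
$\Delta J(g)=J(g)\otimes1+1\otimes J(g)+\kappa(g)$ for an equivariant map $\kappa:\g\to\g\otimes\g$.

\subsubsection{}\label{factor}

\begin{lemma}
Let $L$ be a finite-dimensional simple $Y$-module, and let $\A$ be a unital subalgebra of $\End_\C(L)=L\otimes L^*$ which is also a $Y$-submodule.
Then $L\simeq T\otimes L^0$ for some $Y$-modules $T,L^0$, with $\A=\End_\C(T)\otimes1$.
\end{lemma}

\begin{proof}
Let $I$ be the radical of $\A$. Since $\g$ acts by derivations, it preserves the powers of $I$ and kills the central idempotents.
The action of $J=J(g)$ satisfies the Leibniz rule up to the term given by $\kappa(g)$. It follows that the image of $J:I\to\A/I$ is an ideal, and that
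\[
J^k(a_1\cdots a_k)\equiv k!\,J(a_1)\cdots J(a_k)\pmod I,\qquad a_1,\dots,a_k\in I.
\]
So this ideal is nilpotent, hence zero. Thus $I$ is $Y$-stable, $IL$ is a proper submodule, and $I=0$.
A central idempotent $c$ satisfies $J(c)=2cJ(c)$, so $J(c)=0$ and $cL$ is a submodule.
Therefore $\A$ is a matrix algebra, and $L=T\otimes L^0$ as vector spaces, with $\A=\End_\C(T)\otimes1$.

An operator on $L$ whose commutator preserves $\A$ has the form $a\otimes1+1\otimes a'$.
This applies to the elements of $\g$, so $T$ and $L^0$ are $\g$-modules. By the formula for $\Delta J$ it also applies to $J(g)-\kappa(g)$,
where $\kappa(g)$ acts on $T\otimes L^0$. Taking traceless components gives equivariant operators $J(g)$ on $T$ and $L^0$.
So $L=T\otimes L^0$ as modules over the Hopf algebra $\tilde Y$ generated by $\g$ and $J(\g)$ subject only to equivariance.

By the PBW theorem, $\tilde Y\to Y$ is injective in degree $\le1$ in $J$. Since $n\ge3$, its kernel is generated by a $\g$-module of relations
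which embeds in $\bigwedge^2J(\g)$ by taking leading terms. For such a relation $\rho$, the element $\Delta\rho-\rho\otimes1-1\otimes\rho$ has degree $\le1$
and vanishes in $Y\otimes Y$. So $\rho$ is primitive. As it kills $T\otimes L^0$, it acts on each factor by a scalar.
These scalars vanish because $\bigwedge^2\g$ has no invariants.
\end{proof}

\subsubsection{}
Let $\m,\m'$ be as in the proposition and put $X=L_\m\otimes L_{\m'}$. The anti-automorphism $t_{ij}\mapsto t_{ji}$ gives a duality
which fixes simple modules and reverses tensor products. By Lemma \ref{poles}, $X$ is self-dual.
So a simple submodule of $X$ is also a quotient, and $X$ has a non-scalar endomorphism $\varphi$.

Write $\varphi=\sum a_i\otimes a'_i$ with the number of terms minimal. The $a'_i$ span the image of the homomorphism
$L_\m^*\otimes L_\m\to L_{\m'}\otimes L_{\m'}^*$ adjoint to $\varphi$. So Lemma \ref{factor} applies to the algebra they generate.
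Its analogue for the opposite coproduct applies to the algebra generated by the $a_i$. We obtain
\[
L_\m\simeq L^0\otimes T,\qquad L_{\m'}\simeq T'\otimes L'^0,\qquad\varphi\in\End_Y(T\otimes T'),
\]
where the $a_i$ generate $\End_\C(T)$ and the $a'_i$ generate $\End_\C(T')$.
Drinfeld polynomials are multiplicative, so $T=L_\ft$, $L^0=L_{\m-\ft}$, $T'=L_{\ft'}$ and $L'^0=L_{\m'-\ft'}$ for suitable $\ft,\ft'$.
The product $Z(\ft)\times Z(\ft')$ is reducible.

Condition (3) of Lemma \ref{poles} persists when $L_{\m'}$ is replaced by a tensor factor. By taking contragredients, the same is true of $L_\m$.
Hence $\ft$ and $\ft'$ are stably orthogonal.

Omitting the flips, regard $R_1=R_{\ft',\ft}(z)$ and $R_2=R_{\ft',\ft'}(z)$ as operators on $T'(z)\otimes T\otimes T'$.
By naturality, $\varphi$ commutes with $R_2R_1$. So $R_2^{-1}\varphi R_2=R_1\varphi R_1^{-1}$ is regular at $0$.
Therefore $R_2^{-1}(1\otimes a)R_2$ is regular on $T'\otimes T'$ for $a=a'_i$, and hence for all $a\in\End_\C(T')$.
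Suppose that $R_2$ has a pole. Then so does $R_2^{-1}$, and their leading coefficients $\rho,\rho'$ satisfy $\rho'(1\otimes a)\rho=0$ for all $a$.
The spaces $(1\otimes a)\Im\rho$ span $U\otimes T'$ for some $U\ne0$. Here $U$ is a submodule of $T'$, being the contraction of the submodule $\Im\rho$ with a dual of $T'$.
Thus $U=T'$ and $\rho'=0$, a contradiction.

So $\ft'$ is stably orthogonal to itself, and by symmetry so is $\ft$. Parts (1) and (3) of Proposition \ref{stable} now show that
$\ft$ and $\ft'$ are pseudorigid, with $\ft\perp\m-\ft$ and $\ft'\perp\m'-\ft'$. \qed

\subsection{Proof of Theorem \ref{group}}
Put $\theta=\sum_a\theta_{\p_a}$. Stability will refer to $\theta$.
We identify the group generated by $\NN$ with its image under $\n\mapsto v_\n$.

\subsubsection{}\label{filt}
For $\p\in\{\p_1,\dots,\p_r\}$, let $\Filt(\p)$ be the class of iterated extensions of generic modules of type $\p$.

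\begin{lemma}
Let $x\in\Filt(\p)$ have type $\n$.
\begin{enumerate}
\item We have $\n\in\NN$. Each $\theta_{\p_a}$ is $\ge0$ on submodules of $K(x)$ and $\le0$ on quotients of $H(x)$.
\item If $s\subset K(x)$ is stable, then there is $x'\in\Filt(\p)$ of type $\n'$, with $v_{\n'}=2v_\n+\dv s$, such that $K(x)/s$ embeds in $K(x')$.
\item If $s\subset K(x)$ is stable, then $s$ embeds in $K(x_0)$ for a generic $x_0$ of some type $\p_b$ which is entangled with $\p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A generic module of type $\p$ has no extensions with a general point of $\comp_{\p_a}$. So the same is true of $x$.
This gives $\n\perp\p_a$, and the inequalities follow from \eqref{ext} and \eqref{euler}.
Apply to $x$ an automorphism of $\C$ over $\Qb$ that moves a finitely generated field of definition of $x$ and its filtration to an algebraically independent one.
The resulting module has type $\n$ and has no extensions with $x$, since $\p\perp\p$. So $\n\perp\n$, and $\n\in\NN$ by maximality.

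(2) By (1), all $\theta_{\p_a}$ vanish on $s$, hence so does $\theta_\n$. By \eqref{euler} there is a nonzero map $H(x)\to s$, which is onto by stability.
By \eqref{ext}, the composite $H(x)\to s\subset K(x)$ is the connecting map of an extension $x'=(A',B')$ of $x$ by $x$.
The smallest flag $(\Im A'^i)$ then induces the smallest flag on the quotient, and the flag corresponding to $s$ on the submodule. Both assertions follow.

(3) Put $A$ in Jordan form. The polynomial $B'\mapsto\det\T_{(A,B')}(s)$ on $\cnt_\n$ vanishes at $x$. Let $D$ be an irreducible component of its zero set through $x$.
For every $w\in D$ we have $\Hom(H(w),s)\ne0$, and hence $\Ext^1_\Pi(w,x)\ne0$.
Suppose that $D$ is defined over $\Qb$. Having no extensions with some point of $\comp_\p$ is an open condition satisfied by $x$,
so it holds for some $\Qb$-point $w\in D$. Then $w$ has no extensions with any generic module of type $\p$, hence none with $x$, a contradiction.

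So $D$ is a hypersurface not defined over $\Qb$, and it therefore contains a generic module of type $\n$.
Some generic summand $x_0$ of this module, of type $\p_b$ say, has $\Hom(H(x_0),s)\ne0$.
Then $\Ext^1_\Pi(x_0,x)\ne0$, so $\p_b$ is entangled with $\p$. By \eqref{euler} there is a nonzero map $s\to K(x_0)$, and it is injective by stability.
\end{proof}

\subsubsection{}\label{category}
Let $X_a=L_{\p_a}$. For $\n=\sum k_a\p_a$, let $\CC_\n$ be the category of subquotients of finite direct sums of copies of $\bigotimes X_a^{\otimes k_a}$.
By Lemma \ref{poles} the order of the factors is immaterial. Thus $\CC=\bigoplus_\n\CC_\n$ is an abelian monoidal category.
The weights of $X\in\CC_\n$ satisfy $\theta_{\p_a}(v-v_\n)\ge0$ for all $a$. Define
\[
\omega(X)=\bigoplus_{\theta(v-v_\n)=0}X_v,\qquad W_a=\omega(X_a).
\]

Let $L_{\n'}$ be a simple object of $\CC_\n$. The argument for part (2) in \S\ref{pfstable} shows that $\n'$ is stably orthogonal to every $\p_a$, and then to itself.
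So $\n'\in\NN$. It also shows that $r(v_{\p_a},v_{\n'}-v_\n;z)$ is a unit at $0$. By \eqref{top}, the order $o(v,v')$ of $r(v,v';z)$ at $0$ satisfies
\[
o(v_\m,d)=\theta_\m(d)\qquad\text{whenever }d_{0,k}=0\text{ for all }k.
\]
Hence $\xi_{\n'}\in\omega(L_{\n'})$. So the exact functor $\omega$ is faithful, and the simple objects of $\CC_\n$ are distinguished by the highest weights of their images.

Let $\DD$ be the lattice generated by the differences $v-v_{\p_a}$, for $v$ a weight of $W_a$ and $1\le a\le r$.
By Lemma \ref{support}, each of these is the dimension vector of a semistable submodule of $K(x)$, with $x$ generic of type $\p_a$.
Repeated use of Lemma \ref{filt}(2) shows that $\DD$ lies in the group generated by $\NN$.
Now $o$ is bilinear, $o(v_\n,d)=0$ for $\n\in\NN$ and $d\in\DD$, and $o(d,v)=-o(v,d)$ by \eqref{r}. Therefore
\begin{equation}\label{unit}
r(v_\n+d,v_{\n'}+d';z)/r(v_\n,v_{\n'};z)\ \text{ is a unit at $0$ for all }\n,\n'\in\NN,\ d,d'\in\DD.
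\end{equation}
Its value at $0$ defines a bicharacter $\epsilon$ of the lattice $\Lambda=\Z^r\oplus\DD$, whose elements we write as $(\n,d)$.
The functor $\omega$ takes values in $\Lambda$-graded vector spaces.

\subsubsection{}\label{monoidal}

\begin{lemma}
For $X,X'\in\CC$, the restriction of $\J(z)$ to $\omega(X)\otimes\omega(X')$ is regular at $0$. Its values at $0$ make $\omega$ a monoidal functor.
\end{lemma}

\begin{proof}
Let $\mathbb X,\mathbb X'$ be tensor products of modules $X_a(z_t)$, with a separate variable for each factor, taken over the ring $O$ of formal power series in these variables.
Weight decompositions lift to $O$, so $\omega$ is defined. Let $\mathbb X_{\le h}$ and $\mathbb X_{>h}$ be the sums of the weight spaces with $|v|\le h$ and $|v|>h$.
Then $\omega(\mathbb X_{\le h}\otimes\mathbb X')$ and $\omega(\mathbb X'\otimes\mathbb X_{>h})$ are stable under $\Gamma$.
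The product $R:\mathbb X\otimes\mathbb X'\to\mathbb X'\otimes\mathbb X$ of normalized $R$-matrices is invertible over $O$. It induces a map
\[
\omega(\mathbb X_{\le h}\otimes\mathbb X')\to\omega(\mathbb X'\otimes\mathbb X)/\omega(\mathbb X'\otimes\mathbb X_{>h}).
\]
By \S\ref{rmatrix}, its determinant in bases adapted to the filtrations is, up to sign, a product of the units \eqref{unit}, evaluated at differences of the variables.
So $R^{-1}\omega(\mathbb X'\otimes\mathbb X_{>h})$ is a $\Gamma$-stable complement to $\omega(\mathbb X_{\le h}\otimes\mathbb X')$ over $O$.

Over the fraction field, the filtration by $h$ has a unique $\Gamma$-stable splitting, which is given by $\J$.
Hence $\J$ restricts to an isomorphism $\omega(\mathbb X)\otimes\omega(\mathbb X')\to\omega(\mathbb X\otimes\mathbb X')$ over $O$.
The same uniqueness, for three factors, gives associativity. Now specialize the variables of $\mathbb X$ to $z$ and those of $\mathbb X'$ to $0$,
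and pass to sums and subquotients by naturality.
\end{proof}

\subsubsection{}\label{symmetric}

\begin{lemma}
After multiplying the monoidal structure by a bicharacter of $\Lambda$, the functor $\omega$ takes $R_{\p_a,\p_b}(0)$ to the flip $W_a\otimes W_b\to W_b\otimes W_a$.
\end{lemma}

\begin{proof}
We first show that $c_j(V_k/\F^i_k)$ acts trivially on each weight space $(W_a)_v$ for $j>0$.
Otherwise, apply Lemma \ref{smith} to the difference $\E$ of $V_k/\F^i_k$ and a trivial bundle of the same rank.
For large $p$, some Chern class of $\E^{(p)}$ of degree at least $p^2$ acts non-trivially on $(L_{p\p_a})_{pv}$.
By Lemma \ref{monoidal}, this space is a subquotient of $W_a^{\otimes p}$, with $Q_i(u)$ acting as $Q_i(u)^{\otimes p}$.
By \eqref{chern}, the total Chern class of $\E^{(p)}$ acts on $W_a^{\otimes p}$ as a tensor product of $p$ cohomology classes on varieties $\Phi$ for $\p_a$.
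So its components vanish in degrees greater than $p\max\dim\Phi$, a contradiction.

Thus $\Gamma$ acts by scalars on $(W_a)_v$. By \S\ref{rmatrix}, $\omega(R_{\p_a,\p_b}(0))$ is the flip multiplied by $\epsilon$.
Unitarity of $R$ gives $\epsilon(\mu,\mu')\epsilon(\mu',\mu)=1$, so $\mu\mapsto\epsilon(\mu,\mu)$ is a character of $\Lambda$.
An alternating bicharacter of a lattice has the form $\gamma(\mu,\mu')/\gamma(\mu',\mu)$.
So it remains to show that $\epsilon(\mu,\mu)=1$ for the weights of the $W_a$, which generate $\Lambda$.

An ample tautological class acts trivially on $(W_a)_v$. By the relative hard Lefschetz theorem, this multiplicity space is concentrated
in the middle degree, so it is a quotient of $H_{\dim M}(\Phi)$. As $\Phi$ is paved by affine spaces, $\dim M$ is even.
Hence $\dim\tilde M_v\equiv\dim\mathcal O_{\p_a}\pmod2$ for all weights $v$ of $W_a$.

Finally, compute the leading coefficient of $r(v,v;z)$ at $0$ by grouping the factors in \eqref{r} according to unordered pairs of boxes $(i,k),(j,l)$ with $k\ge l$.
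The contribution of a pair depends only on $k-l$, except for an extra sign when $k=l$ and $i\ne j$, or $k=l+1$ and $i>j$.
The number of these exceptional pairs is $\dim\tilde M_v$. So the leading coefficients for $v$ and $v_{\p_a}$ agree, as required.
\end{proof}

\subsubsection{}
We can now construct $G$. By the reconstruction theorem \cite[\S5.4]{EGNO}, $\omega$ identifies $\CC$ with the category of finite-dimensional comodules over a bialgebra $\mathcal B$.
It is generated by the matrix coefficients of the $W_a$, and it is commutative by Lemma \ref{symmetric}.
Let $\delta\in\mathcal B$ be the product of the determinants of the $W_a$, and let $D\in\CC$ correspond to the comodule $\C\delta$.

We claim that $\delta$ is not a zero divisor. The argument is that of \cite{KKKO}. Let $S$ be a subobject of $D\otimes X$.
Since $\omega(D)$ is a line and $\mathcal B$ is commutative, $S\otimes D=D\otimes S'$ inside $D\otimes X\otimes D$ for some subobject $S'$ of $X\otimes D$.
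Looking at the underlying spaces of these $Y$-modules, we see that $S=D\otimes X'$ for a subspace $X'\subset X$.
It is a submodule, being the image of $D^*\otimes S\to X$.
So twisting by $\delta$ does not change the subcomodules of any direct sum of copies of $\omega(X)$.
Hence it does not change the image of $\mathcal B^*$ in $\End\omega(X)$, and multiplication by $\delta$ preserves the dimension of the space of matrix coefficients of $\omega(X)$.
The claim follows.

Let $G=\operatorname{Spec}\mathcal B[\delta^{-1}]$. It is a closed submonoid, hence a closed subgroup, of $\prod\GL(W_a)$.
By the claim, $\CC$ is a full subcategory of $\operatorname{Rep}G$, closed under subquotients, and every representation belongs to it after twisting by a power of $\delta$.
The $W_a$ are irreducible and their sum is faithful, so $G$ is reductive and $\CC$ is semisimple.

The grading by $\Lambda$ defines a torus in $G$ with character lattice $\Lambda$. By \S\ref{category}, restriction to this torus is injective on the representation ring of $G$.
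In particular, that ring is a domain. The regular representation $U$ of $G/G^0$ satisfies $[U]^2=\dim U\cdot[U]$, so it is trivial and $G$ is connected.
By comparing Krull dimensions, the torus is maximal.

Order $\Lambda$ by refining $(\n,d)\mapsto-|d|$. Then $L_{\n'}\in\CC_\n$ gives the irreducible representation with highest weight $(\n,v_{\n'}-v_\n)$.
Put $\lambda(\n)=(\n,0)$, and define $\underline\alpha\in\DD$ by $\alpha=(0,-\underline\alpha)$. This proves part (1) of the theorem over $Y$.
The multiplicities transfer to $Z(\n)\times Z(\n')$ by \S\ref{functor}. So does semisimplicity, on repeating the argument with a larger $n$ if necessary.

\subsubsection{}
It remains to prove parts (2) and (3). For a simple root $\alpha$, let $h_\alpha(\n)=\langle\lambda(\n),\alpha^\vee\rangle$, and extend $h_\alpha$ linearly.
For $\n\in\NN$ this is the largest $t$ such that $v_\n+t\underline\alpha$ is a weight of $L_\n$. So it can be computed in any $\CC_{\n'}$ that contains $L_\n$.
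If $h_\alpha(\n)>0$, then $W(\n)^{\otimes2}$ has a constituent of highest weight $2\lambda(\n)-\alpha$. Hence
\begin{equation}\label{root}
2\n+\underline\alpha\in\NN,\qquad h_\beta(\underline\alpha)=-\langle\alpha,\beta^\vee\rangle\quad\text{for all simple roots }\beta.
\end{equation}

For each $\alpha$ there is an indecomposable $\p(\alpha)\in\NN$ with $h_\alpha(\p(\alpha))>0$, since $\bigoplus W_a$ is faithful. It is unique.
Indeed, if $\p\ne\q$ both had this property, then the equality $(2\p+\underline\alpha)+2\q=2\p+(2\q+\underline\alpha)$ in the free monoid $\NN$
would make $2\p$ a summand of $2\p+\underline\alpha$. This is impossible, as these are distinct multisegments with the same graded dimension.
Some irreducible representation of $G$ has highest weight orthogonal to all simple coroots except $\alpha^\vee$.
So $h_\beta(\p(\alpha))=0$ for $\beta\ne\alpha$. In view of this, (3) follows from (2), and it suffices to prove (2) for indecomposable $\p,\q\in\NN$.

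We will use the following consequence of Corollary \ref{support}. If $x$ is generic of type $\p_a$ and $y\subset K(x)$ is semistable,
then $v_{\p_a}+\dv y$ is in the convex hull of the weights of $W_a$.
So $\dv y$ is a non-negative combination of the $\underline\beta$, for simple roots $\beta$ of the factor of $G$ (if any) that acts non-trivially on $W_a$.

Suppose that $\p$ and $\q$ are entangled. By \eqref{ext}, after interchanging them if necessary, there is a nonzero map $H(x)\to K(x')$ with $x,x'$ generic of types $\p,\q$.
Its image is semistable by Lemma \ref{filt}(1). Let $s$ be a stable quotient of the image.
Then $\dv s$ is a difference of dimension vectors of semistable submodules of $K(x')$.
By \eqref{euler}, $s$ also embeds in $K(x)$. So the same simple factor acts non-trivially on $W(\p)$ and $W(\q)$.

Conversely, let $\Sigma$ be the set of simple roots $\alpha$ such that $h_\alpha(\n)>0$ for the type $\n$ of some $x\in\Filt(\p)$.
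We show that if $\alpha\in\Sigma$, then $\p(\alpha)$ is entangled with $\p$ and all neighbours of $\alpha$ belong to $\Sigma$.
This will finish the proof, because $\Sigma$ contains the root attached to $\p$, if there is one.

Take such $\alpha$, $x$ and $\n$. Since $v_\n+\underline\alpha$ is a weight of $L_\n$, Lemma \ref{support} gives a submodule of $K(x)$ with dimension vector $\underline\alpha$.
It is semistable. By parts (2) and (3) of Lemma \ref{filt}, each of its stable factors embeds in $K(x_0)$ for a generic $x_0$ of some type $\p_b$.
So their dimension vectors are non-negative combinations of the $\underline\beta$. They add up to $\underline\alpha$, so each is a multiple of $\underline\alpha$.
In particular, $K(x)$ has a stable submodule $s$ with $\dv s=c\,\underline\alpha$, $c>0$.

Apply Lemma \ref{filt}(3) to $s$. The resulting $\p_b$ is entangled with $\p$, and $v_{\p_b}+c\,\underline\alpha$ lies in the convex hull of the weights of $W_b$.
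So $h_\alpha(\p_b)>0$, that is, $\p_b=\p(\alpha)$. Finally, Lemma \ref{filt}(2) gives a member of $\Filt(\p)$ of type $2\n+c\,\underline\alpha$.
By \eqref{root}, $h_\beta$ is positive on this type for every neighbour $\beta$ of $\alpha$. \qed

\begin{thebibliography}{KKKO}

\bibitem[AL]{AL} A.~Aizenbud and E.~Lapid, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties I: definition and properties}, arXiv:2103.12027.

\bibitem[Ara]{Ara} T.~Arakawa, \emph{Drinfeld functor and finite-dimensional representations of Yangian}, Comm. Math. Phys. \textbf{205} (1999).

\bibitem[BKT]{BKT} P.~Baumann, J.~Kamnitzer and P.~Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES \textbf{120} (2014).

\bibitem[BK]{BK} C.~Bushnell and P.~Kutzko, \emph{Semisimple types in $\GL_n$}, Compositio Math. \textbf{119} (1999).

\bibitem[CP]{CP} V.~Chari and A.~Pressley, \emph{A guide to quantum groups}, Cambridge University Press, 1994.

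\bibitem[CG]{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[CBS]{CBS} W.~Crawley-Boevey and J.~Schr\"oer, \emph{Irreducible components of varieties of modules}, J. Reine Angew. Math. \textbf{553} (2002).

\bibitem[DM]{DM} H.~Derksen and V.~Makam, \emph{Polynomial degree bounds for matrix semi-invariants}, Adv. Math. \textbf{310} (2017).

\bibitem[Dri]{Dri} V.~Drinfeld, \emph{Degenerate affine Hecke algebras and Yangians}, Funct. Anal. Appl. \textbf{20} (1986).

\bibitem[Dro]{Dro} J.~Droschl, \emph{Socle formulas and pole orders in type A via vanishing cycles}, arXiv:2612.02107.

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

\bibitem[Fei1]{Fei} J.~Fei, \emph{Tropical $F$-polynomials and general presentations}, arXiv:1911.10513.

\bibitem[Fei2]{Fei2} J.~Fei, \emph{On the general ranks of QP representations}, arXiv:2303.10591.

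\bibitem[GTW]{GTW} S.~Gautam, V.~Toledano Laredo and C.~Wendlandt, \emph{The meromorphic $R$-matrix of the Yangian}, Progr. Math. \textbf{340}, Birkh\"auser, 2021.

\bibitem[GS]{GS} C.~Geiss and J.~Schr\"oer, \emph{Extension-orthogonal components of preprojective varieties}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem[HL]{HL} D.~Hernandez and B.~Leclerc, \emph{A cluster algebra approach to $q$-characters of Kirillov--Reshetikhin modules}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem[KKKO]{KKKO} S.-J.~Kang, M.~Kashiwara, M.~Kim and S.-j.~Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. \textbf{151} (2015).

\bibitem[KL]{KL} Y.-H.~Kiem and J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. \textbf{26} (2013).

\bibitem[Kin]{Kin} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. \textbf{45} (1994).

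\bibitem[LM18]{LM18} E.~Lapid and A.~M\'inguez, \emph{Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field}, Adv. Math. \textbf{339} (2018).

\bibitem[LM20]{LM20} E.~Lapid and A.~M\'inguez, \emph{Conjectures and results about parabolic induction of representations of $\GL_n(F)$}, Invent. Math. \textbf{222} (2020).

\bibitem[LM25]{LM25} E.~Lapid and A.~M\'inguez, \emph{A binary operation on irreducible components of Lusztig's nilpotent varieties II}, arXiv:2111.05162.

\bibitem[LM26]{LM26} E.~Lapid and A.~M\'inguez, \emph{Socle formulas for rigid irreducible components of Lusztig's nilpotent varieties in type $A$}, arXiv:2610.26764.

\bibitem[LS]{LS} E.~Lapid and M.~Shusterman, \emph{A hereditary theorem for rigid and pseudorigid components of Lusztig's nilpotent varieties in type $A$}, arXiv:2609.06601.

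\bibitem[Lec]{Lec} B.~Leclerc, \emph{Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$}, Transform. Groups \textbf{8} (2003).

\bibitem[Lus89]{Lus89} G.~Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[Lus91]{Lus91} G.~Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[Mol]{Mol} A.~Molev, \emph{Yangians and classical Lie algebras}, Amer. Math. Soc., 2007.

\bibitem[Muk]{Muk} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Tata Institute, 1987.

\bibitem[Nak]{Nak} H.~Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem[Var]{Var} M.~Varagnolo, \emph{Quiver varieties and Yangians}, Lett. Math. Phys. \textbf{53} (2000).

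\bibitem[Zel]{Zel} A.~Zelevinsky, \emph{Induced representations of reductive $\mathfrak p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980).

\end{thebibliography}

\end{document}
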